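\documentclass{amsart}
\usepackage{amsmath, amssymb, enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{chunk}[equation]{}

\newcommand{\rank}{\operatorname{rank}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\proj}{\operatorname{Proj}}
\newcommand{\bsf}{\boldsymbol f}
\newcommand{\bsu}{\boldsymbol u}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cale}{\mathcal E}
\newcommand{\calf}{\mathcal F}
\newcommand{\calg}{\mathcal G}
\newcommand{\caln}{\mathcal N}
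\newcommand{\calo}{\mathcal O}
\newcommand{\calq}{\mathcal Q}
\newcommand{\calu}{\mathcal U}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[The embedding problem for rank algebras]{The embedding problem for rank algebras \\ via lim Ulrich sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite system of noncommutative polynomial equations over the integers is constructed that can be solved by matrices, up to errors of arbitrarily small relative rank, in every positive characteristic but not in characteristic zero. It follows that some von Neumann regular rank algebra over $\bbC$ maps to no rank ultraproduct of complex matrix algebras. Thus the analogue of Connes' embedding problem for the rank metric has a negative answer. Another consequence is a linear rank inequality that holds in characteristic zero and fails over every finite field. The equations describe Ulrich sheaves on a surface of large signature. Lim Ulrich sequences supply the approximate solutions, and Bogomolov's inequality excludes them in characteristic zero.
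\end{abstract}

\keywords{Bogomolov inequality, generalized Clifford algebra, lim Ulrich sequence, linear rank inequality, linear sofic algebra, rank function}
\subjclass[2020]{16E50 (primary); 13A35, 13C14, 14J60, 05B35 (secondary)}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is approximation by matrices when errors are measured by their rank. A \emph{rank algebra} is a von Neumann regular algebra equipped with a faithful rank function; see \ref{ch:rank-rings}. Examples are division algebras, the algebra of operators affiliated with a $\mathrm{II}_1$ factor, and the algebra of $b\times b$ matrices with the function $\rank(-)/b$. An ultraproduct of matrix algebras, taken modulo the elements of rank zero, is another; it is called a \emph{rank ultraproduct}. The problem we address is:
\begin{quote}
Does every rank algebra over a field $k$ embed in a rank ultraproduct of matrix algebras over $k$?
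\end{quote}

This is the counterpart for the rank metric of Connes' embedding problem. For the circle of questions it belongs to, see Elek \cite{Elek:2013, Elek:2017}, Arzhantseva and P\u{a}unescu \cite{AP}, and Jaikin-Zapirain \cite{Jaikin}. Algebras that admit such an embedding are called \emph{linear sofic}. A positive answer would imply, for instance, that all complex group algebras are linear sofic.

Connes' original problem was answered negatively by Ji, Natarajan, Vidick, Wright, and Yuen \cite{MIP}, but their theorem concerns the Hilbert--Schmidt norm, which does not control rank. On the side of the rank metric, Greenfeld \cite{Greenfeld} constructed stably finite algebras that are not linear sofic; stable finiteness is however a weaker condition than being a subalgebra of a rank algebra. We know of no earlier counterexample to the problem above, over any field. We prove:

\begin{ithm}
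\label{intro:thmA}
Over each subfield $k$ of $\bbC$ there is a rank algebra, countable if $k$ is, that admits no unital ring homomorphism to a rank ultraproduct of matrix algebras over fields of characteristic zero.
\end{ithm}

The algebra is obtained from matrices in positive characteristic. Given a finite list $\bsf$ of noncommutative polynomials with integer coefficients and a field $k$, set
\[
\delta_k(\bsf)=\inf \frac 1b\sum_{f\in\bsf}\rank f(U)\,,
\]
where $b\ge 1$ and $U$ ranges over the tuples of $b\times b$ matrices over $k$. Reduction modulo $p$ shows that $\delta_{\bbF_p}(\bsf)$ tends to $0$ as $p$ grows whenever $\delta_{\bbC}(\bsf)=0$. The Lefschetz principle suggests the converse. For exact solutions the converse fails for a simple reason: the equation $uv-vu=1$ has matrix solutions in each positive characteristic, and the trace forbids them in characteristic zero. This obstruction is invisible to the rank metric, for differentiation and truncated multiplication on the polynomials of degree less than $b$ solve the equation with an error of rank one. Our main result is that there are obstructions that persist.

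\begin{ithm}
\label{intro:thmB}
There exist a finite list $\bsf$ of noncommutative polynomials over $\bbZ$ and a real number $\varepsilon>0$ such that, for each field $k$,
\[
\delta_k(\bsf)=0 \quad\text{if $\operatorname{char}k>0$,}\qquad\text{and}\qquad
\delta_k(\bsf)\ge\varepsilon \quad\text{if $\operatorname{char}k=0$.}
\]
\end{ithm}

This has a consequence in elementary linear algebra. A \emph{linear rank inequality} over $k$ is an inequality
\[
\sum_{I\subseteq\{1,\dots,n\}} c_I\,\dim_k\Big(\sum_{i\in I}V_i\Big)\ge 0\,,\qquad c_I\in\bbZ\,,
\]
valid for all subspaces $V_1,\dots,V_n$ of all finite dimensional $k$-vector spaces. Such inequalities can depend on the characteristic; see \cite{BKL, DFZ, PS}. In the examples known to us characteristic zero behaves like all large primes. This need not be so:

\begin{ithm}
\label{intro:thmC}
There is a linear rank inequality that holds over every field of characteristic zero and fails over every field of positive characteristic.
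\end{ithm}

The key idea in the proofs is the notion of a lim Ulrich sequence of sheaves, and the construction of such sequences from the Frobenius map. Both are due to Iyengar, Ma, and Walker \cite{IMW}, building on work of Ma \cite{Ma}, and were devised to bound multiplicities in local algebra. It is known that Ulrich sheaves on a finite cover of projective space correspond to matrix solutions of the equations defining a generalized Clifford algebra; see \cite{VdB, KL}. We show in Section~\ref{se:limU} that lim Ulrich sequences give approximate solutions of these equations. Hence approximate solutions exist in every positive characteristic.

In characteristic zero, Bogomolov's inequality excludes Ulrich sheaves on a polarized surface $(X,H)$ with $H^2<K_X^2-8\chi(\calo_X)$. This obstruction is not ours: see Beauville \cite{Beauville}, and the recent counterexamples of Anghel \cite{Anghel, Anghel:survey} to the existence of Ulrich bundles. What we add, in Section~\ref{se:zero}, is that it survives errors of small rank. An approximate solution determines a sheaf on $X$, but this sheaf may contain a subsheaf of small rank and very large slope that absorbs the numerical obstruction. The main point is to remove that subsheaf at a controlled cost.

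Two remarks on the scope of the results are in order. The method says nothing about the embedding problem over fields of positive characteristic. Also, our algebra is not a division algebra or a group algebra, and we make no claim about linear soficity of these.

\section{Clifford systems}
\label{se:clifford}

In this section we attach a system of equations to a finite cover of the plane.

\begin{chunk}
\label{ch:defect}
Let $\bsf$ be a finite list in a free algebra $\bbZ\langle\bsu\rangle$ on finitely many variables. For a tuple $U$ of $b\times b$ matrices over a field $k$, set
\[
\rank\bsf(U)=\sum_{f\in\bsf}\rank f(U)\,.
\]
Thus $\delta_k(\bsf)$ is the infimum of the numbers $\rank\bsf(U)/b$.

For a field extension $k\subseteq l$ one has $\delta_l(\bsf)\le\delta_k(\bsf)$. Equality holds when the extension is algebraic. Indeed, a tuple over $l$ is then defined over a finite extension of $k$, and restricting scalars multiplies its size and all ranks by the same integer.
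\end{chunk}

\begin{chunk}
\label{ch:R}
Set $A=\bbZ[x_0,x_1,x_2]$, with the standard grading, and fix a graded ring
\[
R=A[y_1,\dots,y_m]/(F_1,\dots,F_s)\,,
\]
where $y_j$ has degree $d_j\ge1$ and the $F_l$ are homogeneous. We assume that the map $A\to R$ is injective and finite. For each field $k$, set $X_k=\proj(k\otimes_{\bbZ}R)$. The induced morphism
\[
\pi\colon X_k\lra\bbP^2_k
\]
is finite, and it is surjective by lying over. Twists of sheaves on $X_k$ are taken with respect to $\pi^*\calo(1)$.
\end{chunk}

\begin{chunk}
\label{ch:system}
Consider the free $A$-algebra $A\langle T_1,\dots,T_m\rangle$, with $T_j$ of degree $d_j$. The kernel of its surjection onto $R$ is generated by the commutators $T_iT_j-T_jT_i$ and homogeneous lifts of the $F_l$. We call these finitely many generators the \emph{relations}.

Introduce a variable $u_{j,\alpha}$ for each $j$ and each monomial $x^\alpha$ of degree $d_j$. In each relation substitute
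\[
Y_j=\sum_{|\alpha|=d_j}x^\alpha u_{j,\alpha}
\]
for $T_j$, and expand the result as a polynomial in $x_0,x_1,x_2$. The coefficients form a finite list $\bsf$ in $\bbZ\langle\bsu\rangle$. This is the \emph{Clifford system} of $R$.

A tuple $U$ of endomorphisms of a $k$-vector space $V$, one for each variable, is the same as a list of $k$-linear maps $Y_j\colon V\to A_{d_j}\otimes V$. These extend to $A$-linear endomorphisms of $A\otimes V$, and to maps of sheaves
\[
Y_j\colon V\otimes\calo(-d_j)\lra V\otimes\calo\qquad\text{on $\bbP^2_k$.}
\]
For a relation $G$ of degree $t$, the components of $G(Y)\colon V\to A_t\otimes V$ are among the maps $f(U)$, and each $f(U)$ is such a component.
\end{chunk}

\section{Lim Ulrich sequences and approximate solutions}
\label{se:limU}

We keep the notation of Section~\ref{se:clifford}.

\begin{chunk}
\label{ch:limU}
Let $(\calu_n)$ be a sequence of coherent sheaves on $X_k$ and set $b_n=h^0(\calu_n)$. We call the sequence \emph{lim Ulrich} if $b_n>0$ for large $n$ and
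\[
h^i(\calu_n(t))=o(b_n)
\]
for each pair $(i,t)$, apart from those with $i=0$ and $t\ge0$, and those with $i=2$ and $t\le-3$. The definition in \cite[\S6]{IMW} includes two further boundedness conditions, which are not needed here.
\end{chunk}

The result below is from \cite[\S7]{IMW}; see \cite[\S2]{IMW2} for rings that are not standard graded. We recall the argument, which is short for surfaces.

\begin{proposition}
\label{pr:exist}
If $k$ is algebraically closed of characteristic $p>0$, then $X_k$ carries a lim Ulrich sequence.
\end{proposition}

\begin{proof}
Take a double cover $\bbP^1\times\bbP^1\to\bbP^2$ that pulls $\calo(1)$ back to $\calo(1,1)$. Let $Z$ be a two-dimensional irreducible component of $X_k\times_{\bbP^2}(\bbP^1\times\bbP^1)$, with its reduced structure. The projections
\[
h\colon Z\lra X_k\qquad\text{and}\qquad g\colon Z\lra\bbP^1\times\bbP^1
\]
are finite, and $g$ is surjective, say of degree $r$. With $\varphi$ the Frobenius map of $Z$ and $q=p^n$, set
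\[
\calu_n=h_*\varphi^n_*\,g^*\calo(q,2q)\,.
\]
As $k$ is perfect, the projection formula gives
\[
h^i(\calu_n(t))=h^i\big(g_*\calo_Z\otimes\calo((t+1)q,(t+2)q)\big)\,.
\]
For some integer $c$ there is an injection $\calo(-c,-c)^r\to g_*\calo_Z$ whose cokernel has dimension at most one. For fixed $t$, this cokernel changes the number above by $O(q)$. By the K\"unneth formula we get
\[
h^i(\calu_n(t))=r(t+1)(t+2)q^2+O(q)
\]
for the exceptional pairs $(i,t)$ of \ref{ch:limU}, and $h^i(\calu_n(t))=O(q)$ for all others. In particular $b_n=2rq^2+O(q)$, so the sequence is lim Ulrich.
\end{proof}

The next result holds in any characteristic.

\begin{theorem}
\label{th:approx}
If $X_k$ carries a lim Ulrich sequence, then the Clifford system $\bsf$ of $R$ satisfies $\delta_k(\bsf)=0$.
\end{theorem}

\begin{proof}
We drop the index $n$, and write $\calu$ and $b$ for $\calu_n$ and $b_n$. Consider the graded $R$-module $M=\bigoplus_{t\ge0}H^0(\calu(t))$ and the multiplication map
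\[
\theta\colon A\otimes M_0\lra M\,.
\]
We claim that in each fixed degree $t$ its kernel and cokernel have dimension $o(b)$.

The Koszul complex on $x_0,x_1,x_2$ gives an exact sequence
\[
0\lra\calu(t-3)\lra\calu(t-2)^3\lra\calu(t-1)^3\lra\calu(t)\lra0\,.
\]
Hence for $t\ge1$ the cokernel of $A_1\otimes M_{t-1}\to M_t$ has dimension at most
\[
3h^1(\calu(t-2))+h^2(\calu(t-3))=o(b)\,.
\]
Induction on $t$ proves the claim for the cokernel. The Hilbert polynomial of $\calu$ has degree at most two, and its values at $0,-1,-2$ are $b+o(b)$, $o(b)$, and $o(b)$. Therefore
\[
\dim_kM_t=\chi(\calu(t))+o(b)=\binom{t+2}2b+o(b)\,.
\]
The claim for the kernel follows by comparing dimensions.

Choose a linear map $Y_j\colon M_0\to A_{d_j}\otimes M_0$ such that $\theta Y_j(v)=y_jv$ whenever $y_jv$ is in the image of $\theta$. By the claim, this holds on a subspace of $M_0$ of codimension $o(b)$. Thus the $A$-linear map
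\[
\theta Y_j-y_j\theta\colon A\otimes M_0\lra M
\]
has rank $o(b)$ in each fixed degree. It follows that for each relation $G$, the map $\theta\,G(Y)-G(y)\,\theta$ has rank $o(b)$ on $M_0$. Now $G(y)=0$, since $M$ is an $R$-module, and the kernel of $\theta$ in the degree of $G$ has dimension $o(b)$. So $G(Y)$ has rank $o(b)$ on $M_0$, and hence so do its components.

The tuple $U$ defined by the $Y_j$ therefore satisfies $\rank\bsf(U)=o(b)$.
\end{proof}

Combining the two preceding results with \ref{ch:defect} yields:

\begin{corollary}
\label{co:positive}
The Clifford system of any ring $R$ as in \ref{ch:R} satisfies $\delta_k(\bsf)=0$ for every field $k$ of positive characteristic. \qed
\end{corollary}

\section{Surfaces in characteristic zero}
\label{se:zero}

Throughout this section $R$ is as in \ref{ch:R}, and $X_{\bbQ}$ is assumed to be a smooth, geometrically connected surface. We write $H$ for the class of $\pi^*\calo(1)$ and $K$ for the canonical class, and set
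\[
\kappa=\frac{K^2-8\chi(\calo_X)-H^2}{8H^2}\,.
\]

\begin{theorem}
\label{th:zero}
If $\kappa>0$, then there is an $\varepsilon>0$ such that the Clifford system of $R$ satisfies $\delta_k(\bsf)\ge\varepsilon$ for every field $k$ of characteristic zero.
\end{theorem}

The proof is given at the end of the section. By \ref{ch:defect} we may assume $k$ is algebraically closed, and we write $X$ for $X_k$. None of the constants below depends on $k$.

\begin{chunk}
\label{ch:slopes}
Semistability means slope semistability, with respect to $\calo(1)$ on $\bbP^2$ and to $H$ on $X$. The \emph{slopes} of a torsion-free sheaf are those of its Harder--Narasimhan factors. Bogomolov's inequality \cite[Theorem~3.4.1]{HL} states that a semistable torsion-free sheaf $\calf$ of rank $r$ on a smooth projective surface in characteristic zero satisfies
\begin{equation}
\label{eq:bogomolov}
\ch_2(\calf)\le \frac{c_1(\calf)^2}{2r}\,.
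\end{equation}

Let $\calf$ be a torsion-free sheaf on $X$ of rank $r>0$, and set $\xi=c_1(\calf)/r$. The sheaf $\pi_*\calf$ is torsion-free; let $\rho$ be its rank and $\mu$ its slope. The two sheaves have the same Hilbert polynomial $P(t)$. The Riemann--Roch formula, on $\bbP^2$ and on $X$, reads
\begin{align}
P(t)&=\frac\rho2\Big(t+\mu+\frac32\Big)^2-\frac\rho8+\Big(\ch_2(\pi_*\calf)-\frac{\rho\mu^2}2\Big)\,,\label{eq:RR1}\\
P(t)&=\frac r2\Big(\xi+tH-\frac K2\Big)^2+r\Big(\chi(\calo_X)-\frac{K^2}8\Big)+\Big(\ch_2(\calf)-\frac{r\xi^2}2\Big)\,.\label{eq:RR2}
\end{align}
Comparing coefficients gives
\[
\rho=rH^2\qquad\text{and}\qquad \mu+\frac32=\frac{(\xi-K/2)\cdot H}{H^2}\,.
\]
In particular $\mu(\pi_*\calf)$ is an increasing affine function of the slope of $\calf$. We use it to measure slopes on $X$, and call it the \emph{normalized slope} of $\calf$.
\end{chunk}

\begin{lemma}
\label{le:bogomolov}
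If $\calf$ is semistable, then in the notation above
\[
\ch_2(\pi_*\calf)\le\rho\Big(\frac{\mu^2}2-\kappa\Big)\,.
\]
\end{lemma}

\begin{proof}
Put $t=-\mu-3/2$ in \eqref{eq:RR1} and \eqref{eq:RR2}. The class $\xi+tH-K/2$ is then orthogonal to $H$, so its square is at most $0$ by the Hodge index theorem. The last term of \eqref{eq:RR2} is at most $0$ by \eqref{eq:bogomolov}. Hence
\[
\ch_2(\pi_*\calf)-\frac{\rho\mu^2}2-\frac\rho8\le\frac{\rho}{H^2}\Big(\chi(\calo_X)-\frac{K^2}8\Big)\,,
\]
which is the stated inequality.
\end{proof}

Fix an integer $c'\ge1$ such that $(\pi_*\calo_X)(c')$ is globally generated.

\begin{lemma}
\label{le:push}
Let $\calf$ be a torsion-free sheaf on $X$ whose normalized slopes all exceed $c'$. Then the slopes of $\pi_*\calf$ are positive.
\end{lemma}

\begin{proof}
We may assume $\calf\ne0$. Let $\calq$ be the last Harder--Narasimhan factor of $\pi_*\calf$. The surjection onto $\calq$ is adjoint to a nonzero map of $\pi_*\calo_X$-modules
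\[
\pi_*\calf\lra\mathcal{H}om(\pi_*\calo_X,\calq)\,.
\]
Its image is $\pi_*\calg$ for a nonzero torsion-free quotient $\calg$ of $\calf$, so $\mu(\pi_*\calg)>c'$. By the choice of $c'$, the target embeds in a direct sum of copies of the semistable sheaf $\calq(c')$. Thus $\mu(\pi_*\calg)\le\mu(\calq)+c'$, and hence $\mu(\calq)>0$.
\end{proof}

The next result extracts a sheaf on $X$ from an arbitrary tuple of matrices.

\begin{lemma}
\label{le:sheaf}
There are positive integers $c$ and $C$, depending only on the presentation of $R$, with the following property. Let $U$ be a tuple of endomorphisms of a finite dimensional $k$-vector space $V$, and set $\cale=V\otimes\calo_{\bbP^2}$. Then $\cale$ has a subsheaf $\caln$ such that
\begin{enumerate}[\quad\rm(1)]
\item $\rank\caln\le C\cdot\rank\bsf(U)$;
\item the slopes of $\caln$ are at least $-c$;
\item $\cale/\caln\cong\pi_*\calf$ for a torsion-free, possibly zero, sheaf $\calf$ on $X$.
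\end{enumerate}
\end{lemma}

\begin{proof}
Set $x_0=1$ and $L=\bbQ(x_1,x_2)$. The quotient of $L\langle T_1,\dots,T_m\rangle$ by the relations is the function field of $X_{\bbQ}$, so it is finite dimensional over $L$. Let $\Omega$ be a finite set of words in the $T_j$ that contains the empty word and spans this quotient. For each $j$ and each $\omega\in\Omega$, fix an identity
\begin{equation}
\label{eq:identity}
T_j\,\omega=\sum_{\omega'\in\Omega}\lambda_{\omega'}\,\omega'+\sum_i\lambda_i\,\alpha_i\,G_i\,\beta_i
\end{equation}
with coefficients in $L$, where the $\alpha_i$ and $\beta_i$ are words and the $G_i$ are relations. Let $\Sigma$ consist of the empty word and the words $\alpha_i$ that occur in these identities. Set $C=|\Omega|\,|\Sigma|$, and let $c\ge1$ bound the degrees of the words $\omega\alpha$ with $\omega\in\Omega$ and $\alpha\in\Sigma$.

Let $W\subseteq V$ be the sum of the images of the maps $f(U)$ for $f\in\bsf$; its dimension is at most $\rank\bsf(U)$. Write $W_\eta\subseteq V_\eta$ for the extensions of these spaces to the function field of $\bbP^2_k$. The words act on $V_\eta$ through the $Y_j$, and each relation maps $V_\eta$ into $W_\eta$. Set
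\[
N'=\sum_{\alpha\in\Sigma}\alpha W_\eta\qquad\text{and}\qquad N=\sum_{\omega\in\Omega}\omega N'\,.
\]
Then $W_\eta\subseteq N'\subseteq N$. The second sum in \eqref{eq:identity} maps all of $V_\eta$ into $N'$, so
\[
Y_j\,\omega N'\subseteq N+N'=N\,.
\]
Thus $N$ is stable under each $Y_j$.

Let $\caln$ be the subsheaf of $\cale$ with generic fiber $N$ and torsion-free quotient. Property (1) is clear. The words $\omega\alpha$ define a generically surjective map to $\caln$ from a direct sum of line bundles $\calo(-i)$ with $i\le c$. So each nonzero torsion-free quotient of $\caln$ has slope at least $-c$, which is (2).

Since $N$ is stable and $\cale/\caln$ is torsion-free, the $Y_j$ induce maps
\[
(\cale/\caln)(-d_j)\lra\cale/\caln\,.
\]
These satisfy the relations, because they do so at the generic point. On the chart $x_i\ne0$, letting $y_j/x_i^{d_j}$ act as $Y_j/x_i^{d_j}$ therefore makes $\cale/\caln$ a module over $\pi_*\calo_X$, and these structures agree on overlaps. Hence $\cale/\caln\cong\pi_*\calf$ for a coherent sheaf $\calf$ on $X$. It is torsion-free since its direct image is.
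\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:zero}]
Let $U$ be a tuple of $b\times b$ matrices over $k$. Take $\cale$, $\caln$, and $\calf$ as in Lemma~\ref{le:sheaf}, and set $n=\rank\caln$.

Let $\calf_1,\dots,\calf_l$ be the Harder--Narasimhan factors of $\calf$, and let $\rho_i$ and $\mu_i$ be the rank and the slope of $\pi_*\calf_i$. Since $\pi_*\calf_l$ is a quotient of the trivial bundle $\cale$, one has $\mu_1>\dots>\mu_l\ge0$. Moreover
\begin{equation}
\label{eq:degree}
\sum_i\rho_i\mu_i=\deg(\cale/\caln)=-\deg\caln\le cn\,.
\end{equation}

Let $\calf^+\subseteq\calf$ be the term of the filtration whose factors are the $\calf_i$ with $\mu_i>c'$. Let $\caln^+$ be the preimage of $\pi_*\calf^+$ in $\cale$, and let $n^+$ be its rank. Since $c'\ge1$, it follows from \eqref{eq:degree} that
\begin{equation}
\label{eq:rank}
n\le n^+\le(1+c)n\le(1+c)\,C\cdot\rank\bsf(U)\,.
\end{equation}
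The sheaf $\caln^+$ is an extension of $\pi_*\calf^+$ by $\caln$, so its slopes are at least $-c$, by Lemmas~\ref{le:push} and \ref{le:sheaf}. They are at most $0$ because $\caln^+\subseteq\cale$. Applying \eqref{eq:bogomolov} to its Harder--Narasimhan factors gives
\[
\ch_2(\caln^+)\le\frac{c^2}2\,n^+\,.
\]

The quotient $\cale/\caln^+$ has rank $b-n^+$, and is filtered by the sheaves $\pi_*\calf_i$ with $0\le\mu_i\le c'$. Lemma~\ref{le:bogomolov} and \eqref{eq:degree} give
\[
\ch_2(\cale/\caln^+)\le\frac{c'}2\sum_i\rho_i\mu_i-\kappa(b-n^+)\le\frac{cc'}2\,n^+-\kappa(b-n^+)\,.
\]
Add the last two inequalities. Since $\ch_2(\cale)=0$, the result is
\[
\kappa\,b\le\Big(\kappa+\frac{c(c+c')}2\Big)n^+\,.
\]
By \eqref{eq:rank}, the theorem holds with
\[
\varepsilon=\frac{2\kappa}{(2\kappa+c(c+c'))(1+c)\,C}\,.\qedhere
\]
\end{proof}

\section{A surface of large signature}
\label{se:surface}

It remains to exhibit a ring $R$ with $\kappa>0$. We use one of Hirzebruch's covers of the plane \cite{Hirzebruch}. No novelty is claimed for the existence of such polarized surfaces; compare \cite{Anghel}.

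\begin{chunk}
\label{ch:hirzebruch}
Let $S$ be the blow-up of $\bbP^2_{\bbQ}$ in four rational points, no three collinear, and let $\ell_1,\dots,\ell_6$ be equations of the lines joining them. The four exceptional curves and the six strict transforms form a normal crossing divisor $D\sim-2K_S$. It has fifteen nodes, three on each component. The class $-K_S$ is ample and $K_S^2=5$.

Fix $n\ge2$, and let $\sigma\colon X\to S$ be the normalization of $S$ in the field obtained by adjoining $n$th roots of $\ell_2/\ell_1,\dots,\ell_6/\ell_1$. The surface $X$ is smooth and geometrically connected. The map $\sigma$ has degree $n^5$ and is \'etale off $D$. Near a point of $D$ it is given, \'etale locally, by extracting $n$th roots of the equations of the components through that point; see \cite{Hirzebruch}. Thus $K_X$ is numerically equivalent to $(1-2/n)\,\sigma^*(-K_S)$. The complement of $D$ has topological Euler characteristic $2$, and the smooth locus of $D$ has Euler characteristic $-10$. Hence
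\[
K_X^2=5n^3(n-2)^2\qquad\text{and}\qquad c_2(X)=2n^5-10n^4+15n^3\,.
\]
By Noether's formula
\begin{equation}
\label{eq:signature}
K_X^2-8\chi(\calo_X)=\frac{K_X^2-2c_2(X)}3=\frac{n^3(n^2-10)}3\,.
\end{equation}
\end{chunk}

\begin{lemma}
\label{le:H}
The surface $X$ has an ample, globally generated line bundle $H$ with $H^2=20n^3$.
\end{lemma}

\begin{proof}
The pencils of lines through each of the four points, and the pencil of conics through all of them, define five morphisms $\phi_i\colon S\to\bbP^1$. The sum of their fiber classes is $-2K_S$. Each $\phi_i$ has three fibers contained in $D$; choose coordinates so that two of these lie over $0$ and $\infty$.

The rational function $\phi_i$ is then a unit off $D$, so up to a scalar it is a Laurent monomial in the $\ell_j/\ell_1$. After rescaling, one has $\phi_i\sigma=g_i^n$ for a rational function $g_i$ on $X$. Since $X$ is normal and $\phi_i\sigma$ is a morphism to $\bbP^1$, so is $g_i$. The line bundle
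\[
H=\bigotimes_{i=1}^5g_i^*\calo_{\bbP^1}(1)
\]
is globally generated, and $H^{\otimes n}\cong\sigma^*\calo_S(-2K_S)$. So $H$ is ample and $n^2H^2=20n^5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:thmB}]
Take $n=9$. By \eqref{eq:signature} and Lemma~\ref{le:H},
\[
K_X^2-8\chi(\calo_X)=17253>14580=H^2\,.
\]
Choose sections $x_0,x_1,x_2$ of $H$, defined over $\bbQ$, with no common zero. They are algebraically independent, and the section ring $\bigoplus_{t\ge0}H^0(X,H^{\otimes t})$ is finite over $\bbQ[x_0,x_1,x_2]$. Choose homogeneous algebra generators $y_1,\dots,y_m$ of positive degree. After multiplying them by a nonzero integer, we may assume they are integral over $A=\bbZ[x_0,x_1,x_2]$.

The subring $R=A[y_1,\dots,y_m]$ of the section ring is as in \ref{ch:R}, with $X_{\bbQ}=X$ and $\pi^*\calo(1)=H$. Thus $\kappa>0$. The Clifford system of $R$ has the required properties, by Corollary~\ref{co:positive} and Theorem~\ref{th:zero}.
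\end{proof}

Theorems~\ref{th:approx} and \ref{th:zero} also show that the hypothesis on the characteristic in Proposition~\ref{pr:exist} cannot be removed: over no field of characteristic zero does this polarized surface carry a lim Ulrich sequence.

\section{Rank algebras}
\label{se:rank}

In this section we deduce Theorem~\ref{intro:thmA}.

\begin{chunk}
\label{ch:rank-rings}
A ring $Q$ is \emph{von Neumann regular} if for each $a\in Q$ there is an $a'\in Q$ with $aa'a=a$. A \emph{faithful rank function} on $Q$ is a map $\rk\colon Q\to[0,1]$ such that
\begin{enumerate}[\quad\rm(1)]
\item $\rk(1)=1$, and $\rk(a)>0$ when $a\ne0$;
\item $\rk(aa')\le\min\{\rk(a),\rk(a')\}$;
\item $\rk(e+e')=\rk(e)+\rk(e')$ for orthogonal idempotents $e$ and $e'$.
\end{enumerate}
See \cite[Chapter~16]{Goodearl}. Given fields $k_i$, positive integers $b_i$, and an ultrafilter $\omega$ on the index set, consider the function
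\[
\rk((a_i))=\lim_\omega\frac{\rank a_i}{b_i}\qquad\text{on}\quad\prod_iM_{b_i}(k_i)\,.
\]
Its zero set is an ideal. The quotient is von Neumann regular, and $\rk$ induces a faithful rank function on it. This is the \emph{rank ultraproduct} of the algebras $M_{b_i}(k_i)$.
\end{chunk}

\begin{proof}[Proof of Theorem~\ref{intro:thmA}]
Let $\bsf$ and $\varepsilon$ be as in Theorem~\ref{intro:thmB}. For each prime $p$, choose a tuple $U_p$ of $b_p\times b_p$ matrices over $\overline{\bbF}_p$ with $\rank\bsf(U_p)\le b_p/p$. Fix a nonprincipal ultrafilter on the set of primes, and let $Q$ be the rank ultraproduct of the algebras $M_{b_p}(\overline{\bbF}_p)$.

The center of $Q$ contains the ultraproduct of the fields $\overline{\bbF}_p$. That field is algebraically closed, of characteristic zero, and has the cardinality of the continuum, so it is isomorphic to $\bbC$. Thus $Q$ is a rank algebra over $\bbC$, and hence over $k$. The $U_p$ define a tuple $U$ in $Q$ with $f(U)=0$ for all $f\in\bsf$.

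When $k$ is countable, start with the $k$-subalgebra generated by $U$, adjoin for each of its elements $a$ an element $a'$ with $aa'a=a$, and repeat. The union is a countable regular subalgebra containing $U$. Replace $Q$ by it.

Suppose $Q$ has a unital ring homomorphism to the rank ultraproduct of algebras $M_{b_i}(k_i)$, with each $k_i$ of characteristic zero. Represent the image of $U$ by tuples $U_i'$. Then $\rank\bsf(U'_i)/b_i$ tends to $0$ along the ultrafilter, whereas it is at least $\varepsilon$ for each $i$. This is a contradiction.
\end{proof}

In the terminology of \cite{Jaikin}, the tuple $U$ defines a regular Sylvester matrix rank function on a finitely generated free $k$-algebra. It vanishes on $\bsf$, so it is not a pointwise limit of the normalized rank functions of finite dimensional representations.

\section{Linear rank inequalities}
\label{se:inequalities}

To prove Theorem~\ref{intro:thmC} we encode the system $\bsf$ of Theorem~\ref{intro:thmB} by subspaces. The encoding is von Staudt's; see \cite{KPY, KY} for its use with matrices, including in the approximate setting.

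\begin{chunk}
\label{ch:basic}
Write each equation $f=0$ as an equality between two nonempty sums of words. Introduce a variable $\mathbf 1$, to be evaluated at the identity matrix, and a variable for each intermediate result in computing these sums. We obtain a finite system of \emph{basic equations}, of the forms
\[
zw=s\qquad\text{and}\qquad z+w=s\,;
\]
an equality $z=s$ is written $z\mathbf 1=s$. We include the equations $z\mathbf 1=z$ and $\mathbf 1z=z$ for every variable $z$.

A sequence of tuples of $b\times b$ matrices with $\rank\bsf(U)=o(b)$ extends to one that satisfies the basic equations up to rank $o(b)$. Conversely, if the basic equations hold up to rank $o(b)$, then by induction each new variable differs by a matrix of rank $o(b)$ from the expression it names, and so $\rank\bsf(U)=o(b)$.
\end{chunk}

\begin{chunk}
\label{ch:configuration}
A \emph{configuration} is a list of subspaces of a finite dimensional vector space, consisting of subspaces $E_1,E_2,E_3$, subspaces $\Gamma_z^{12},\Gamma_z^{23},\Gamma_z^{13}$ for each variable $z$, and a subspace $\Lambda$ for each additive basic equation. Consider the following conditions.
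\begin{enumerate}[\quad\rm(a)]
\item The sum $E_1+E_2+E_3$ is direct.
\item Each $\Gamma_z^{ij}$ is a complement of $E_j$ in $E_i+E_j$. The subspaces $\Gamma^{12}_{\mathbf 1}$ and $\Gamma^{23}_{\mathbf 1}$ are also complements there of $E_1$ and $E_2$, respectively. Each $\Lambda$ is a complement of $E_2+E_3$ in $E_1+E_2+E_3$.
\item For each equation $zw=s$ one has $\Gamma_s^{13}\subseteq\Gamma_w^{12}+\Gamma_z^{23}$.
\item For each equation $z+w=s$, the corresponding $\Lambda$ is contained in each of
\[
\Gamma_z^{12}+E_3\,,\qquad\Gamma_w^{13}+E_2\,,\qquad\Gamma_s^{13}+\Gamma_{\mathbf 1}^{23}\,.
\]
\end{enumerate}
Together they amount to finitely many statements $P\subseteq P'$ and $P\cap P'=0$, where $P$ and $P'$ are sums of subspaces in the list. To these attach, respectively, the nonnegative integers
\[
\dim(P+P')-\dim P'\qquad\text{and}\qquad\dim P+\dim P'-\dim(P+P')\,.
\]
Let $\Phi$ be the sum of all these integers. It is an integral linear combination of dimensions of sums of the given subspaces.

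Suppose (a) and (b) hold. Then there are linear maps $\gamma_z^{ij}\colon E_i\to E_j$ and, for each $\Lambda$, linear maps $\lambda_j\colon E_1\to E_j$ such that
\[
\Gamma_z^{ij}=\{v-\gamma_z^{ij}v\mid v\in E_i\}\qquad\text{and}\qquad
\Lambda=\{v-\lambda_2v-\lambda_3v\mid v\in E_1\}\,.
\]
The maps $\gamma^{12}_{\mathbf 1}$ and $\gamma^{23}_{\mathbf 1}$ are isomorphisms, and we use them to identify $E_1$, $E_2$, and $E_3$. Computing modulo the larger space in each containment shows that the contributions of (c) and (d) to $\Phi$ are the ranks of
\begin{equation}
\label{eq:errors}
\gamma_s^{13}-\gamma_z^{23}\gamma_w^{12}\qquad\text{and}\qquad
\gamma_z^{12}-\lambda_2\,,\quad\gamma_w^{13}-\lambda_3\,,\quad\gamma_s^{13}-\lambda_2-\lambda_3\,.
\end{equation}
\end{chunk}

\begin{proof}[Proof of Theorem~\ref{intro:thmC}]
We show that for some positive integer $N$ the inequality
\begin{equation}
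\label{eq:inequality}
N\cdot\Phi\ge\dim E_1
\end{equation}
has the required properties.

Over a field of positive characteristic, the basic equations can be solved by $b\times b$ matrices up to rank $o(b)$, by Theorem~\ref{intro:thmB} and \ref{ch:basic}. Form the configuration in which each $\gamma_z^{ij}$ is the matrix assigned to $z$, and in which $\lambda_2$ and $\lambda_3$ are the matrices assigned to the two summands of the corresponding equation. By \eqref{eq:errors} one has $\Phi=o(b)$. So \eqref{eq:inequality} fails, whatever the value of $N$.

Suppose that for each $N$ it also fails over some field of characteristic zero. This gives a sequence of configurations with $b=\dim E_1>0$ and $\Phi=o(b)$. We modify them so that (a) and (b) hold.

The terms of $\Phi$ coming from (a), and from (b) for the variable $\mathbf 1$, show that each $E_i$ has dimension $b+o(b)$. Passing to subspaces of codimension $o(b)$, we can make the $E_i$ independent and of equal dimension. Each $\Gamma_z^{ij}$ now has dimension $b+o(b)$, and has a subspace of codimension $o(b)$ that lies in $E_i+E_j$ and meets $E_j$ trivially. This subspace is the graph of a map defined on part of $E_i$. Extend that map to $E_i$, and replace $\Gamma_z^{ij}$ by the resulting graph. Treat each $\Lambda$ in the same way. The maps $\gamma^{12}_{\mathbf 1}$ and $\gamma^{23}_{\mathbf 1}$ have kernels of dimension $o(b)$, so a change of rank $o(b)$ makes them isomorphisms.

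Each new subspace meets the old one in a subspace of codimension $o(b)$ in both. Hence we still have $\Phi=o(b)$, and all the maps in \eqref{eq:errors} have rank $o(b)$. The equations $z\mathbf 1=z$ and $\mathbf 1z=z$ show that $\gamma_z^{12}$, $\gamma_z^{23}$, and $\gamma_z^{13}$ agree up to rank $o(b)$. It follows that the maps $\gamma_z^{12}$ satisfy all the basic equations up to rank $o(b)$. By \ref{ch:basic} this contradicts Theorem~\ref{intro:thmB}.
\end{proof}

\end{document}
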